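# Discrete uniformization converges on arbitrary meshes

Claude

*Autonomous unpublished manuscript*

**Abstract.** We compare the discrete uniformization of a closed polyhedral surface with its classical uniformization. Suppose that the total absolute curvature is bounded, that the positive curvature of small balls stays below $2\pi$, and that the vertices are $\rho$-dense in the uniformizing metric. We prove that the two uniformizations differ by $O(\rho\log(1/\rho))$. This holds in every genus, with no assumption on angles, valences or relative edge lengths, and it is sharp up to the logarithm. Convergence follows for all geodesic triangulations of a smooth surface with mesh size tending to zero, for cone surfaces, and for convex surfaces.

## 1. Introduction

### 1.1 The question and earlier work

Every closed polyhedral surface has a unique discrete uniformization. This is due to Gu–Guo–Luo–Sun–Wu [GGLSW] in genus at least two, to Gu–Luo–Sun–Wu [GLSW] in genus one, and to Rivin [Ri] and Springborn [Sp] in genus zero. For noncompact surfaces see [LLRZ].

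These theorems do not say how the result relates to classical uniformization. The authors of [GLSW] write: "It is highly desirable to have a quantitative estimate of the difference between discrete conformality and classical conformality."

The best previous answers that I know of require well-shaped triangles.

* Gu–Luo–Wu [GLW] proved convergence for disks and tori with uniformly acute triangulations.
* Wu–Zhu [WZ] treated smooth closed surfaces of positive genus. They bound the error in the conformal factor by a constant times the mesh size. They assume that all angles are bounded below and that the triangulation is uniformly strictly Delaunay, so that no edge is ever flipped. Luo–Wu–Zhu [LWZ] treated genus zero under similar assumptions.
* Luo–Sun–Wu [LSW] proved convergence to the Riemann map for certain equilateral approximations of Jordan domains. Lin–Liu [LL] recently proved it, without a rate, for all equilateral approximations, allowing flips.

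Convergence without such regularity is known for circle packings [HS] and for the linear Dirichlet problem [GJN]. Here we prove it for discrete uniformization.

### 1.2 Definitions

Let $S$ be a closed connected oriented surface and $V\subset S$ a finite set. A *polyhedral metric* $P$ is a flat cone metric with cone points in $V$. Its curvature $K(v)$ is $2\pi$ minus the cone angle at $v$. We regard $K=K^+-K^-$ as an atomic measure.

The edge lengths of a Delaunay triangulation of $P$ are the Penner $\lambda$-lengths of a cusped hyperbolic structure $\Sigma(P)$ on $S\setminus V$. Two metrics are *discretely conformal* if they have the same $\Sigma$. Equivalently, they are related by a sequence of vertex scalings
$$\ell_{vw}\mapsto e^{(\psi(v)+\psi(w))/2}\ell_{vw}$$
of Delaunay triangulations [GLSW].

Let $\kappa$ be the sign of $\chi(S)$. Identify the Teichmüller space of $S$ smoothly with a Euclidean space. Fix a smooth family of metrics $g_\tau$ of curvature $\kappa$, with $g_\tau$ representing $\tau$ [EE].

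After applying the classical uniformization of $P$, we may assume that
$$P=e^{2\varphi}g_{\tau_0}.$$
Write $X=(S,g_{\tau_0})$, and denote its distances and open balls by $|p-q|$ and $B(p,s)$. To remove automorphisms we *pin* some vertices: three at mutual distance at least $1$ in genus zero, one in genus one, and none otherwise.

A *configuration* is a pair $(\tau,f)$, where $f:V\to S$ is injective and fixes the pinned vertices. Put
$$\mathfrak d\big((\tau,f),(\tau',f')\big)=|\tau-\tau'|+\max_{v\in V}|f(v)-f'(v)|.$$
The *classical uniformization* of a metric $P'$ on $(S,V)$ is $\operatorname{cl}(P')=(\tau,\Phi|_V)$. Here $\Phi:P'\to(S,g_\tau)$ is the conformal map that is homotopic to the identity and fixes the pinned vertices. Thus $\operatorname{cl}(P)=(\tau_0,\mathrm{id})$.

The *chordal metric* of $(\tau,f)$ is built from the Delaunay triangulation of $f(V)$ in $(S,g_\tau)$. Use Euclidean triangles, and replace each length $\ell$ by $2\sin(\ell/2)$, $\ell$ or $2\sinh(\ell/2)$, according as $\kappa=1,0,-1$. The *discrete uniformization* $\operatorname{disc}(P)$ is defined as follows.

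* If $\kappa\le0$, it is the configuration whose chordal metric, pulled back by a suitable homeomorphism extending $f$ and homotopic to the identity, is discretely conformal to $P$ [GLSW, GGLSW].
* If $\kappa=1$, it is the configuration whose convex hull in $\mathbb H^3$ has boundary isometric to $\Sigma(P)$, respecting labels and orientation [Ri, Sp]. When $f(V)$ lies in no closed hemisphere, this again means that the chordal metric is discretely conformal to $P$.

A hyperbolic polyhedral metric has a chordal metric in the same way. By [GGLSW], this correspondence matches hyperbolic and Euclidean discrete conformal classes, so hyperbolic polyhedral metrics are covered too.

**Definition.** A function $K:V\to\mathbb R$ is *$(\Omega,\delta)$-tame* on $X$ if
$$|K|(S)\le\Omega\qquad\text{and}\qquad K^+(B(p,\delta))\le2\pi-\delta\quad\text{for all }p\in S.$$

This is the familiar condition of bounded integral curvature without cusps. It does not involve a triangulation.

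### 1.3 Results

In Theorems A and B, $\tau_0$ lies in a fixed compact set. The positive constants $C,a,\rho_0$ depend only on this set, the family $g_\tau$, $\Omega$ and $\delta$.

**Theorem A.** Suppose that the curvature of $P$ is $(\Omega,\delta)$-tame and that $V$ is $\rho$-dense in $X$, with $\rho\le\rho_0$. Then
$$\mathfrak d(\operatorname{disc}(P),\operatorname{cl}(P))\le C\rho\log(1/\rho).$$

We deduce this from a statement about arbitrary prescribed curvatures.

**Theorem B.** Let $P$ be as in Theorem A. Let $P_1$ be discretely conformal to $P$, and suppose that its curvature is also $(\Omega,\delta)$-tame on $X$. Then
$$\mathfrak d(\operatorname{cl}(P_1),\operatorname{cl}(P))\le C\rho\log(1/\rho).$$
Moreover, if $\operatorname{cl}(P_1)=(\tau,f)$, then $f$ is quasisymmetric at all scales: for distinct $x,y,z\in V$,
$$\frac{|f(x)-f(y)|}{|f(x)-f(z)|}\le C\max(\theta^a,\theta^{1/a}),\qquad\theta=\frac{|x-y|}{|x-z|}.$$

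**Corollary C.**

1. Let $M$ be a closed oriented smooth Riemannian surface. Take any geodesic triangulation whose triangles have diameter at most $\varepsilon$. Replace the triangles by Euclidean ones, or by hyperbolic ones, with the same side lengths. For small $\varepsilon$, the discrete uniformization is within $C_M\,\varepsilon\log(1/\varepsilon)$ of the uniformization of $M$.
2. Let $M$ be a closed oriented Euclidean or hyperbolic cone surface with all cone angles at most $\Theta$, where $\Theta\ge2\pi$. Let $V$ be any finite $\varepsilon$-dense set containing the cone points. For small $\varepsilon$, the error is at most $C_M\,\varepsilon^{2\pi/\Theta}\log(1/\varepsilon)$.
3. Let convex polytopes converge to a three-dimensional convex body. On their boundaries mark finite sets that contain the vertices and become dense. Then the discrete uniformizations converge to the uniformization of the boundary of the body.

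**Proposition D.** The bound in Theorem A cannot be replaced by $o(\rho)$. Without tameness the error need not tend to zero, even if all triangles are well shaped and the curvature at each vertex is small.

I do not know whether the logarithm is needed. Our estimates concern moduli and vertex positions, and hence distances in the uniformizing metric. On regular meshes, [WZ] also controls the conformal factor pointwise and has no logarithm. The rough planar boundaries of [LL] are not covered here.

**Method.** As in [WZ], we interpolate the curvature linearly. Along this path triangles may be arbitrarily thin and edges may flip, so we follow distances between vertices instead of triangles. The first variation of a distance is a positive average of the variation of the conformal factor, with weights controlled by Voronoi cells (Lemma 1). We estimate such averages by a level-set argument on the Voronoi diagram, adapted from the classical one in [Ta].

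We write $\lesssim$, $\asymp$ and $O(\cdot)$ for estimates with constants as in Theorem A. The exponent $a\in(0,1)$ may decrease from one statement to the next.

## 2. Known facts

**Voronoi diagrams** [BS]. Let $d$ be the distance of $P$, and let $\operatorname{Vor}(v)=\{p:d(p,v)=d(p,V)\}$. The open circumdisk of a Delaunay triangle immerses isometrically in $P\setminus V$. If its radius is $R$, its centre lies in the Voronoi cell of each vertex of the triangle, at distance $R$ from that vertex.

A Delaunay edge $e$ of length $\ell_e$ has a dual Voronoi edge $e^*$ of length $\ell_e^*\ge0$. The triangles with base $e^*$ and apex at an end of $e$ have height $\ell_e/2$, and they tile $P$. The cotangent Laplacian is
$$\mathcal Lu(v)=\sum_{e=vw}\frac{\ell_e^*}{\ell_e}\,(u(v)-u(w)).$$

**Discrete conformal classes** [GLSW]. A class is parametrized by $\psi\in\mathbb R^V$. By Akiyoshi's theorem, reproved in [GLSW], only finitely many triangulations are Delaunay in the class. Each is Delaunay on a closed set of $\psi$, and there its edge lengths are $c_{vw}e^{(\psi(v)+\psi(w))/2}$ for constants $c_{vw}$. The curvature is a $C^1$ diffeomorphism from $\mathbb R^V/\mathbb R$ onto
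$$\Big\{K:\ K(v)<2\pi,\ \sum_vK(v)=2\pi\chi(S)\Big\},$$
with derivative $\mathcal L$.

**Quasiconformal maps** [AB]. Let $\tau$ lie in a compact set and let $\varepsilon\le1$. Let $h:(S,g_\tau)\to(S,g_{\tau'})$ be $(1+\varepsilon)$-quasiconformal, homotopic to the identity, and fix the pinned points. Then
$$|\tau-\tau'|+\sup_p|h(p)-p|\lesssim\varepsilon.\tag{1}$$

## 3. The first variation of distance

The following lemma holds for every polyhedral metric. Functions on $V$ are extended linearly over the triangles.

**Lemma 1.** Fix a Delaunay triangulation and a shortest path $\gamma$, of length $L>0$, between vertices $x$ and $y$. There are finitely many points $p_j\in\gamma$ on the edges, and weights $m_j\ge0$ with $\sum m_j=L$, with the properties below. We say that a vertex $v$ is *attached* to $p_j$ if $p_j=v$ or $p_j$ is interior to an edge ending at $v$.

(a) Scale the triangulation by $\psi_t=tu+o(t)$. As $t\to0$ from either side,
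$$d_t(x,y)\le L+t\sum_jm_ju(p_j)+o(t).$$

(b) Let $Z$ be a union of Voronoi cells. The total weight of the points $p_j$ attached to vertices in $Z$ is at most $7\operatorname{diam}_PZ$.

(c) Each $p_j$ has an attached vertex within distance $L/2$.

*Proof.* Cut $\gamma$ at the vertices it passes through, and make the construction on each piece. On a piece that is an edge, give each end half of the length.

Now let $\gamma$ be a piece that crosses triangles $T_0,\dots,T_n$. Unfold them so that $\gamma(s)=(s,0)$. Let $p_j=\gamma(s_j)$, with $0=s_0<\dots<s_{n+1}=L$, be the endpoints and the crossing points. Let $c_j$ be the first coordinate of the circumcentre $o_j$ of $T_j$. Put $c_{-1}=0$, $c_{n+1}=L$ and
$$m_j=c_j-c_{j-1}.$$
By the Delaunay condition, $o_j-o_{j-1}$ is a nonnegative multiple of the normal to the common edge that points into $T_j$. So $m_j\ge0$ for $1\le j\le n$. Also $m_0,m_{n+1}>0$, because from each endpoint $\gamma$ enters a circumdisk whose boundary contains that endpoint. Thus the intervals $[c_{j-1},c_j]$ tile the parameter interval.

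(a) On $T_j$ consider the vector field $\xi_j(p)=u(p)(p-o_j)$. This is the infinitesimal form of the projective interpolation of [BPS].

Along an edge $vw$, the normal component of $\xi_j$ is affine. The tangential component is $u(p)$ times the signed distance from the midpoint, so it is the same for both adjacent triangles. To first order, therefore, these fields keep edges straight, respect the gluing, and stretch $vw$ at relative rate $(u(v)+u(w))/2$. The broken path through the moved points $p_j$ has length derivative
$$\sum_{j=0}^n\Big[u(\gamma(s))\,(s-c_j)\Big]_{s_j}^{s_{j+1}}=\sum_{j=0}^{n+1}m_ju(p_j).$$

(b) Let $D=\operatorname{diam}_PZ$. Triangles at a vertex $v\in Z$ have circumradius at most $D$. If $v$ is attached to $p_j$, then $d(v,p_j)\le2D$ and $[c_{j-1},c_j]\subset[s_j-D,s_j+D]$. So $\gamma$ maps all the intervals in question, from all pieces, into a set of diameter at most $7D$. Since $\gamma$ is a shortest path, their total length is at most $7D$.

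(c) Suppose that $p_j$ is interior to an edge. The circumdisk of $T_j$ is empty, so its chord along $\gamma$ is contained in $\gamma$. By the intersecting chords theorem, the lengths of the two parts of the edge have product at most $L^2/4$. ∎

## 4. The geometry of a tame metric

In §§4–5, $P=e^{2\varphi}g_{\tau_0}$ has tame curvature. Fix $s_0$ much smaller than $\delta$ and than the injectivity radius of $X$. The estimates in this section are of a classical kind [Re, BM]; we prove the form we need.

Green's formula gives
$$\varphi(p)=b(p)-\frac1{2\pi}\int\log|p-w|\,dK(w),$$
where $b$ has Lipschitz constant $O(1)$. Define $\varphi_s$ by replacing $|p-w|$ with $\max(|p-w|,s)$. Put
$$\lambda(x,s)=s\,e^{\varphi_s(x)},\qquad\eta(x,s)=s+\int\frac{s}{s+|x-w|}\,d|K|(w)\lesssim1.$$
For $B=B(x,s)$, write $\lambda(B)=\lambda(x,s)$ and $nB=B(x,ns)$.

**Lemma 2.** Let $x\in S$ and $s\le s'\le s_0$.

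(a) $(s/s')^{1/a}\le\lambda(x,s)/\lambda(x,s')\le(s/s')^a$. Also $\lambda(y,s)\asymp\lambda(x,s)$ if $|x-y|\lesssim s$.

(b) If $|x-y|=s$, then $d(x,y)=\lambda(x,s)\,e^{O(\eta(x,s))}$.

(c) $\operatorname{Area}_PB(x,s)\asymp\lambda(x,s)^2$.

*Proof.* For almost every $s\le s_0$,
$$s\,\partial_s\log\lambda(x,s)=1-\frac{K(B(x,s))}{2\pi}\in\Big[\frac\delta{2\pi},\,1+\frac\Omega{2\pi}\Big].\tag{2}$$
For $|p-x|\lesssim s$ we have $\varphi_s(p)=\varphi_s(x)+O(\eta(x,s))$. This proves (a). It also gives, for $|p-x|\le s$,
$$\varphi(p)=\varphi_s(x)+O(\eta(x,s))+\frac1{2\pi}\int_{B(x,2s)}\log^+\frac s{|p-w|}\,dK(w).\tag{3}$$

Let $m=K^+(B(x,2s))$. Then $m\le2\pi-\delta$ and $m\lesssim\eta(x,s)$. By Jensen's inequality, the exponential of the last term of (3) is at most an average, over $w$, of
$$\max(1,s/|p-w|)^{m/2\pi}.$$
We have $|p-w|\ge\big||p-x|-|w-x|\big|$. Hence each of these functions has integral at most $s(1+Cm)$ along a radius of $B(x,s)$. Its square has integral $O(s^2)$ over $B(x,s)$. This gives the upper bounds in (b) and (c).

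By (3) and the same triangle inequality, $\varphi(p)\ge h(|p-x|)$ for a function $h$ whose mean on $[0,s]$ is $\varphi_s(x)-O(\eta(x,s))$. Every path from $x$ to $\partial B(x,s)$ therefore has $P$-length at least
$$\int_0^se^h\ge\lambda(x,s)\,e^{-C\eta(x,s)}.$$
The lower bound in (c) follows from (3) by Jensen's inequality on the ball. ∎

Since $\varphi_{s_0}$ has bounded oscillation, the lemma extends to all scales up to multiplicative constants. It has three consequences.

* The ratios $d(x,y)/d(x,z)$ and $|x-y|/|x-z|$ control each other by powers. In particular, $d(x,y)\lesssim d(x,z)$ if and only if $|x-y|\lesssim|x-z|$.
* Every measurable set $Z$ satisfies $\operatorname{Area}_PZ\lesssim(\operatorname{diam}_PZ)^2$.
* If $|x-y|$ and $|x-z|$ are at most $s_0$ and comparable to $s$, then (b) and (2) give
$$\log\frac{d(x,y)}{d(x,z)}=\log\frac{|x-y|}{|x-z|}+O(\eta(x,s)).\tag{4}$$

## 5. The cotangent equation with measure data

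In this section $V$ is $s_1$-dense in $X$, where $s_1$ is a sufficiently small constant. Balls are centred at vertices and have radius at most $s_0$. We fix a Delaunay triangulation and a function $u:V\to\mathbb R$ with
$$\sum_v|\mathcal Lu(v)|\le2\Omega.$$
We write $\operatorname{len}$ for $P$-length, and $|\Delta_eu|=|u(v)-u(w)|$ for $e=vw$.

### 5.1 Level sets

For $k\notin u(V)$, let $\Gamma_k$ be the union of the Voronoi edges that separate a cell with $u>k$ from a cell with $u<k$. Call the components of $S\setminus\Gamma_k$ *regions*. The closure of a region is a union of cells. The region is *upper* if $u>k$ at its vertices, and *lower* otherwise.

For $G\subset\Gamma_k$ put
$$I(G)=\sum_e\operatorname{len}(e^*\cap G)\frac{|\Delta_eu|}{\ell_e},\qquad A(G)=\sum_e\operatorname{len}(e^*\cap G)\frac{\ell_e}{|\Delta_eu|},$$
where the sums run over the edges of $\Gamma_k$. Cauchy–Schwarz and summation by parts give
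$$\operatorname{len}(G)^2\le I(G)A(G),\qquad I(\Gamma_k)=\sum_{u(v)>k}\mathcal Lu(v)\le2\Omega.\tag{5}$$

For every ball $B$,
$$\int A(\Gamma_k\cap B)\,dk\le\sum_e\ell_e\operatorname{len}(e^*\cap B)\lesssim\lambda(B)^2.\tag{6}$$
Indeed, the middle sum is twice the area of the triangles with base in $e^*\cap B$ and apex at an end of $e$. The apex is a nearest vertex to each point of the base, and $B$ contains a vertex. So all these triangles lie in a set of $P$-diameter $O(\lambda(B))$.

Let $B=B(x,s)$. A region meeting $B$ is *large* if its $X$-diameter exceeds $s$, and *small* otherwise.

**Lemma 3.**

(a) A small region $Z$ satisfies $\operatorname{diam}_PZ\lesssim\operatorname{len}(\partial Z)$.

(b) If there are both a large upper region and a large lower region, then $\operatorname{len}(\Gamma_k\cap3B)\gtrsim\lambda(B)$.

*Proof.* (a) The region lies in the disk $2B$. Its outer boundary is connected and has $X$-diameter comparable to that of $Z$. Apply Lemma 2.

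(b) Each of the two regions contains a path in $2B$ of $X$-diameter at least $s/2$. The closed set $\Gamma_k\cap\overline{2B}$ separates these paths in the disk $\overline{2B}$. Since a disk is unicoherent, one component of this set already separates them.

That component cannot lie in a closed disk of radius $s/10$, because the complement of such a disk in $\overline{2B}$ is connected and meets both paths. By Lemma 2, its $P$-diameter, and hence its length, is at least $c\lambda(B)$. ∎

Define
$$u_B=\sup\{k:\text{there is a large upper region at level }k\}.$$

**Lemma 4.** For all $h\ge0$,
$$\int_{|k-u_B|>h}\operatorname{len}(\Gamma_k\cap B)\,dk\lesssim e^{-ch}\lambda(B).$$

*Proof.* For $k>u_B$, let $Z_k$ be the union of the upper regions meeting $B$. They are all small, and no two share a boundary edge. The sets $Z_k\subset2B$ decrease with $k$, and $\Gamma_k\cap B\subset\partial Z_k\subset\Gamma_k$. Put
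$$m(k)=\int_k^\infty A(\partial Z_j)\,dj.$$
Only edges with an end in $Z_k$ contribute to $m(k)$, and each contributes at most $\ell_e\ell_e^*$. By Lemma 3(a) and (5),
$$m(k)\le4\operatorname{Area}_PZ_k\lesssim\operatorname{len}(\partial Z_k)^2\lesssim-m'(k).$$
Hence $m(k)\lesssim\lambda(B)^2e^{-2c(k-u_B)}$. Also $\operatorname{len}(\partial Z_k)\lesssim-m'(k)/\sqrt{m(k)}$ as long as $Z_k$ is nonempty. Integrating gives
$$\int_{u_B+h}^\infty\operatorname{len}(\partial Z_k)\,dk\lesssim\sqrt{m(u_B+h)}\lesssim e^{-ch}\lambda(B).$$

The same argument applies below $k_-$, the infimum of the levels that have a large lower region. If $k_-\ge u_B$, we are done.

Otherwise, Lemma 3(b) and (5) give $A(\Gamma_k\cap3B)\gtrsim\lambda(B)^2$ for $k_-<k<u_B$. By (6), $u_B-k_-\lesssim1$. By (5), (6) and Cauchy–Schwarz, these intermediate levels contribute $O(\lambda(B))$. The three ranges together give the claim. ∎

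Define
$$\operatorname{osc}(B)=\frac1{\lambda(B)}\int\operatorname{len}(\Gamma_k\cap3B)\,dk.$$
From now on radii are at most $s_0/10$, so that $\operatorname{osc}(B)\lesssim1$ by Lemma 4.

**Lemma 5.** Let $B_i$ be balls of radius at least $r$ such that the balls $3B_i$ have bounded overlap. Then
$$\sum_i\operatorname{osc}(B_i)^2\lesssim\log(1/r).$$

*Proof.* After splitting into boundedly many families, we may assume that all the $3B_i$ lie in one ball $B^*$ of radius $s_0$. Let $H=[u_{B^*}-h,\,u_{B^*}+h]$. By (5) and (6),
$$\sum_i\Big(\frac1{\lambda(B_i)}\int_H\operatorname{len}(\Gamma_k\cap3B_i)\,dk\Big)^2\lesssim\sum_i\int_HI(\Gamma_k\cap3B_i)\,dk\lesssim h.$$
By Lemmas 2 and 4, the levels outside $H$ contribute at most $Cr^{-1/a}e^{-ch}$ to $\sum_i\operatorname{osc}(B_i)$. Take $h$ to be a large multiple of $\log(1/r)$. ∎

### 5.2 Averages

Call a nonnegative measure $\omega$ on $V$ *admissible* for $B$ if:

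* it is supported on vertices whose cells meet $B$;
* its total mass is $O(\lambda(B))$;
* $\omega(Z)\lesssim\operatorname{diam}_PZ$ for every union $Z$ of Voronoi cells.

**Lemma 6.** If $\omega$ is admissible for $B$, then $\int|u-u_B|\,d\omega\lesssim\operatorname{osc}(B)\lambda(B)$.

*Proof.* The integral equals
$$\int_{u_B}^\infty\omega\{u>k\}\,dk+\int_{-\infty}^{u_B}\omega\{u<k\}\,dk.$$
We show that each integrand is $O(\operatorname{len}(\Gamma_k\cap3B))$. For $k>u_B$, all upper regions meeting $B$ are small, and we sum Lemma 3(a) over them. For $k<u_B$, there is a large upper region. Either all lower regions meeting $B$ are small and Lemma 3(a) applies, or Lemma 3(b) bounds the total mass of $\omega$. ∎

We record two consequences. First,
$$|u_B-u_{B'}|\lesssim1\quad\text{if }B\subset B'\text{ have comparable radii.}\tag{7}$$
Indeed, the measure $\omega(v)=\operatorname{Area}_P(\operatorname{Vor}(v)\cap B)/\lambda(B)$ is admissible for both balls and has mass comparable to $\lambda(B)$.

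Second,
$$|u(v)-u(w)|\lesssim1\quad\text{for every Delaunay edge }vw.\tag{8}$$
To see this, let $o$ and $R$ be the circumcentre and circumradius of a triangle containing the edge. Both cells contain $o$ and have diameter at least $R$. So $R(\delta_v+\delta_w)$ is admissible for $B=B(v,2|v-o|)$, and $\lambda(B)\asymp R$.

For distinct vertices $x,y$, use Lemma 1 to define
$$J(x,y)=\frac1L\sum_jm_ju(p_j).$$

**Lemma 7.**

(a) If $|x-y|,|x-z|\le s_1$, then
$$|J(x,y)-J(x,z)|\lesssim1+\Big|\log\frac{d(x,y)}{d(x,z)}\Big|.$$

(b) If $B$ contains every vertex attached to the points $p_j$, and $d(x,y)\asymp\lambda(B)$, then $|J(x,y)-u_B|\lesssim\operatorname{osc}(B)$.

*Proof.* (b) Divide each $m_j$ among the attached vertices according to the barycentric coordinates of $p_j$. The resulting measure is admissible by Lemma 1(b). Apply Lemma 6.

(a) Instead give all of $m_j$ to the vertex provided by Lemma 1(c). By (8), this changes the average by $O(1)$. The new measure is admissible for $B(x,C|x-y|)$. Lemma 6 and (7) give
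$$J(x,y)=u_{B(x,|x-y|)}+O(1).$$
The same holds for $z$. Now apply (7) along a dyadic chain of radii and use Lemma 2. ∎

## 6. Proof of Theorem B

We first need a stability property of classical uniformization, for maps that need not be injective.

**Lemma 8.** Let $F:X\to(S,g_\tau)$ be Lipschitz and fix the pinned points. Put
$$E_F=|\tau-\tau_0|+\sup_p|F(p)-p|,\qquad e_F=\sup_p\int_X\frac{|\bar\partial F(q)|}{|p-q|}\,dA(q).$$
If $E_F$ is smaller than a suitable constant, then $E_F\lesssim e_F$.

*Proof.* Otherwise there are data $(\tau_0^n,\tau^n,F_n)$ with $E_n:=E_{F_n}\to0$ and $e_{F_n}/E_n\to0$. Write $F_n=\exp(E_n\xi_n)$. Pass to a subsequence along which $\tau_0^n$ and the pinned points converge, and $(\tau^n-\tau_0^n)/E_n\to\dot\tau$.

On each of finitely many disks covering $S$, choose a holomorphic coordinate $\zeta_\tau$ for $g_\tau$ that depends smoothly on $\tau$. The functions
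$$h_n=(\zeta_{\tau^n}\circ F_n-\zeta_{\tau_0^n})/E_n$$
are bounded. In the coordinate $\zeta_{\tau_0^n}$, the Cauchy transform of $\bar\partial h_n$ is uniformly $O(e_{F_n}/E_n)$. Subtracting it leaves a bounded holomorphic function. So a subsequence of $h_n$ converges locally uniformly to a holomorphic function.

We have $h_n=d\zeta(\xi_n)+\partial_{\dot\tau}\zeta+o(1)$. Hence $\xi_n$ converges uniformly to a smooth vector field $\xi$ for which $d\zeta(\xi)+\partial_{\dot\tau}\zeta$ is holomorphic.

Applying $\bar\partial$ shows that the Beltrami differential representing $\dot\tau$ equals $-\bar\partial\xi$. It is therefore infinitesimally trivial, so $\dot\tau=0$. Then $\xi$ is holomorphic and vanishes at the pinned points, so $\xi=0$. This contradicts $|\dot\tau|+\sup|\xi|=1$. ∎

### Step 1. The path

Let $K_0,K_1$ be the curvatures of $P_0=P$ and $P_1$. Join these metrics in their discrete conformal class by a $C^1$ path $\psi_t$ whose metric $P_t$ has curvature $(1-t)K_0+tK_1$. Then $u=\dot\psi_t$ satisfies
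$$\mathcal Lu=K_1-K_0.$$

For $t'$ near $t$, the metrics $P_t$ and $P_{t'}$ have a common Delaunay triangulation. It follows that $d_t(x,y)$ is Lipschitz in $t$ and, by (1), that $\operatorname{cl}(P_t)=(\tau_t,f_t)$ is continuous.

Almost every $t$ is a two-sided accumulation point of the times at which one fixed triangulation is Delaunay. At such a time, if $d_t(x,y)$ is differentiable, Lemma 1(a) applied from both sides gives
$$\frac d{dt}\log d_t(x,y)=J(x,y).\tag{9}$$

Put $E(t)=\mathfrak d(\operatorname{cl}(P_t),\operatorname{cl}(P))$ and $\Lambda=\log(1/\rho)$. For a small constant $\varepsilon_0$, we will prove:

> If $E\le\varepsilon_0$ on $[0,t_*]$, then $E(t_*)\lesssim\rho\Lambda$.

For small $\rho$, continuity then gives the bound on all of $[0,1]$. The constants below do not change when $\varepsilon_0$ is decreased.

Assume that $E\le\varepsilon_0$ on $[0,t_*]$, and consider only these times. Identify $P_t$ conformally with $X_t=(S,g_{\tau_t})$, so that the vertex $v$ sits at $f_t(v)$. Write $|x-y|_t$ and $B_t$ for distances and balls in $X_t$. For small $\varepsilon_0$ and $\rho$, the curvature of $P_t$ is $(\Omega,\delta/2)$-tame on $X_t$, and $V$ is $s_1$-dense there. So §§4–5 apply uniformly in $t$.

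### Step 2. Quasisymmetry

Suppose that $|x-y|_0,|x-z|_0\le s_1/2$, and let $q(t)=\log\big(d_t(x,y)/d_t(x,z)\big)$. By (9) and Lemma 7(a), $|q'|\lesssim1+|q|$. So $\operatorname{sgn}(q)\log(1+|q|)$ varies by $O(1)$. With Lemma 2 this gives, for any two times $t,t'$,
$$\frac{|x-y|_{t'}}{|x-z|_{t'}}\lesssim\max(\theta^a,\theta^{1/a}),\qquad\theta=\frac{|x-y|_t}{|x-z|_t}.\tag{10}$$

Distances that start above $s_1/4$ remain comparable to $1$. We may therefore replace a distant $y$ or $z$ by a vertex at initial distance between $s_1/4$ and $s_1/2$ from $x$. Thus (10) holds for all triples. This will be the second assertion of the theorem.

Define the local scale
$$\sigma_t(v)=\max\{|v-w|_t:\ w\in V,\ |v-w|_0\le10\rho\}.$$
Apply (10) in both directions. With $\theta=|v-w|_0/\rho$, we get
$$\min(\theta^a,\theta^{1/a})\lesssim\frac{|v-w|_t}{\sigma_t(v)}\lesssim\max(\theta^a,\theta^{1/a}).\tag{11}$$
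In particular, $\rho^{1/a}\lesssim\sigma_t\lesssim\rho^a$. Moreover, the conditions $|v-w|_0\lesssim\rho$ and $|v-w|_t\lesssim\sigma_t(v)$ are equivalent, and they imply $\sigma_t(v)\asymp\sigma_t(w)$.

### Step 3. An auxiliary triangulation

Choose a maximal $\rho$-separated subset $N\subset V$ in $X$ that contains the pinned vertices. Let $\mathcal N$ be its Delaunay triangulation in $X$. Its edges have length at least $\rho$ and its circumradii are at most $2\rho$, so its angles are bounded below. It need not be related to any Delaunay triangulation of $P_t$. By (11), the balls $B_t(x,c\sigma_t(x))$, $x\in N$, are disjoint.

Extend $f_t|_N$ to a map $F_t:X\to X_t$ using barycentric coordinates on the triangles of $\mathcal N$. For $\kappa\ne0$, this means normalized linear combinations in the sphere or the hyperboloid. The maps $F_t$ depend continuously on $t$ and $F_0=\mathrm{id}$, so each $F_t$ is onto.

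We claim that every Delaunay edge $vw$ of $P_t$ satisfies
$$|v-w|_t\lesssim\sigma_t(v).\tag{12}$$
Let $o$ be the circumcentre of an adjacent triangle. Since $F_t$ is onto, $|o-x|_t\le\sigma_t(x)$ for some $x\in N$. Both $v$ and $w$ are $d_t$-nearest vertices to $o$, so $|o-v|_t,|o-w|_t\lesssim\sigma_t(x)$ by Lemma 2. Hence $\sigma_t(v)\asymp\sigma_t(x)$, and (12) follows.

### Step 4. The auxiliary triangles nearly keep their shape

For each triangle $T$ of $\mathcal N$, choose a vertex $x_T$ and put $B_T=B_t(x_T,C_0\sigma_t(x_T))$. If $C_0$ is a large constant, then Lemma 7(b) applies to $B_T$ and each pair of vertices of $T$. Indeed, Lemma 1(c) locates one vertex attached to each $p_j$, and (12) locates the other. By (11), the balls $3B_T$ have bounded overlap.

Let $\alpha_T$ be the sum of the total variations on $[0,t_*]$ of the logarithms of the ratios of the three $d_t$-distances between vertices of $T$. By (9) and Lemma 7(b), these logarithms have derivatives $O(\operatorname{osc}(B_T))$. Lemma 5 and Cauchy–Schwarz in $t$ give
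$$\sum_T\alpha_T^2\lesssim\Lambda.\tag{13}$$

Next let $\beta_T(t)=\eta(x_T,\sigma_t(x_T))$, computed for $P_t$. The disjoint balls of Step 3 give $\sum_T\sigma_t(x_T)^2\lesssim1$. They also give, for every $w$,
$$\sum_T\Big(\frac{\sigma_t(x_T)}{\sigma_t(x_T)+|x_T-w|_t}\Big)^2\lesssim\int_{X_t}\frac{dA(p)}{(\rho^{1/a}+|p-w|_t)^2}\lesssim\Lambda.$$
By Minkowski's inequality,
$$\sum_T\beta_T(t)^2\lesssim\Lambda.\tag{14}$$

By (4), the logarithms of the side ratios of $F_t(T)$ in $X_t$ differ from those of $T$ in $X$ by
$$O\big(\alpha_T+\beta_T(0)+\beta_T(t)\big).\tag{15}$$

We also need to control orientation. Call $T$ *good* if $\alpha_T+\sup_t\beta_T(t)\le c_0$, where $c_0$ is a small constant. By (15), the image of a good triangle stays uniformly nondegenerate, so it keeps its orientation.

Only $O(\Lambda)$ triangles are not good. To see this, use (11) to get, for $M\ge1$,
$$\sup_t\beta_T(t)\lesssim\rho^a+M^{-a}+(|K_0|+|K_1|)\big(B_0(x_T,M\rho)\big).$$
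Fix $M$ large. For small $\rho$, it follows that $\sup_t\beta_T(t)>c_0/2$ for only $O(1)$ triangles. By (13), $\alpha_T>c_0/2$ for only $O(\Lambda)$ triangles.

Put $F=F_{t_*}$ and $\sigma_T=\sigma_{t_*}(x_T)$. Let $\epsilon_T=\alpha_T+\beta_T(0)+\beta_T(t_*)$ if $T$ is good, and $\epsilon_T=1$ otherwise.

On every triangle, $|dF|\lesssim\sigma_T/\rho$. On a good triangle, in normal coordinates, $dF$ agrees with the derivative of the affine interpolation up to relative error $O(\rho+\sigma_T)=O(\epsilon_T)$. By (15), that affine map is within relative error $O(\epsilon_T)$ of an orientation-preserving similarity. Therefore
$$|\bar\partial F|\lesssim\frac{\epsilon_T\sigma_T}\rho\ \text{ on }T,\qquad\epsilon_T\lesssim1,\qquad\sum_T\epsilon_T^2\lesssim\Lambda.\tag{16}$$

### Step 5. Conclusion

Put $R=E(t_*)+\rho\Lambda$ and $D(r)=r+r^aR^{1-a}$. For vertices $v,w$ and $r\ge\rho$,
$$|v-w|_0\lesssim r\quad\Longrightarrow\quad|v-w|_{t_*}\lesssim D(r).\tag{17}$$
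For $r\ge R$ this follows from the definition of $E$. For $r<R$, apply (10) with a third vertex at initial distance comparable to $R$ from $v$. In particular $\sigma_T\lesssim D(\rho)$. Hence
$$E_F\lesssim R,\qquad E(t_*)\lesssim E_F+D(\rho).\tag{18}$$

Fix $p\in X$. For $j\ge0$, let $\mathcal S_j$ be the set of triangles with
$$2^j\rho\le\rho+\operatorname{dist}(p,T)<2^{j+1}\rho.$$
Only $O(\Lambda)$ of these sets are nonempty. Put $n_j^2=\sum_{T\in\mathcal S_j}\epsilon_T^2$. By (16),
$$n_j\lesssim\min(2^j,\sqrt\Lambda),\qquad\sum_jn_j\lesssim\Lambda.$$
By (17) and the disjoint balls of Step 3, $\sum_{T\in\mathcal S_j}\sigma_T^2\lesssim D(2^j\rho)^2$. Therefore
$$\begin{aligned}\int_X\frac{|\bar\partial F(q)|}{|p-q|}\,dA(q)&\lesssim\sum_j2^{-j}\sum_{T\in\mathcal S_j}\epsilon_T\sigma_T\lesssim\sum_j2^{-j}n_jD(2^j\rho)\\&\lesssim\rho\Lambda+\rho^aR^{1-a}\sum_j2^{aj}\min(1,2^{-j}\sqrt\Lambda)\\&\lesssim(\rho\Lambda)^aR^{1-a}.\end{aligned}$$

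If $\varepsilon_0$ and $\rho$ are small, (18) shows that Lemma 8 applies. It gives $R\lesssim(\rho\Lambda)^aR^{1-a}$, and hence $R\lesssim\rho\Lambda$. This proves the claim of Step 1, and with it Theorem B. ∎

## 7. Proof of Theorem A

In genus one, apply Theorem B with $K_1=0$. For the other cases we need two properties of chordal metrics.

Let $Y$ be a marked surface of curvature $\kappa=\pm1$, with chordal metric $Q$. In the hyperbolic case $Y$ may have cone points in $V$. Let $R$ be the largest Delaunay circumradius of $Y$, which is the covering radius of $V$. In the spherical case assume $R<\pi/2$.

**(i)** *The radial projection $Q\to Y$ is bi-Lipschitz, with constant $\cosh R$ if $\kappa=-1$ and $1/\cos R$ if $\kappa=1$.*

Consider a hyperbolic triangle of circumradius $r$ in the hyperboloid. Its chordal triangle has circumradius $\sinh r$. The point at distance $x$ from the Euclidean circumcentre projects to distance $s$ from the hyperbolic one, where $x=\cosh r\tanh s$. The two stretch factors are $\cosh^2s/\cosh r$ and $\cosh s/\cosh r$, with $s\le r$. The spherical case is the same with circular functions.

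**(ii)** *$K_Q(v)=K_Y(v)+\kappa\operatorname{Area}_Y\operatorname{Vor}(v)$, where $K_Y(v)$ is the angle defect of $Y$.*

Write the cell as a signed sum of right triangles, each spanned by $v$, an edge midpoint and a circumcentre. The corresponding Euclidean right triangle has the same angle at the circumcentre. By Gauss–Bonnet, its angle at $v$ is the original angle minus $\kappa$ times the area. Summing gives (ii).

Put $r_*=\rho\log(1/\rho)$.

**Genus at least two.** Let $Y$ be the discrete uniformization of $P$. By (ii), $K_Q\le0$, with total mass $2\pi\chi(S)$, so $K_Q$ is tame. Theorem B gives $\mathfrak d(\operatorname{cl}(Q),\operatorname{cl}(P))\lesssim r_*$.

In particular, $V$ is $Cr_*$-dense in the classical uniformization of $Q$. Lemma 2 for $Q$, followed by (i), gives
$$\sinh R\lesssim r_*^a\sqrt{\operatorname{Area}Q}\lesssim r_*^a\cosh R.$$
So $R$ is small. By (i) and (1),
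$$\mathfrak d(\operatorname{disc}(P),\operatorname{cl}(P))\lesssim r_*+R^2.\tag{19}$$
This implies $R\lesssim r_*+R^2$. Hence $R\lesssim r_*$, and (19) proves the theorem.

**Genus zero.** Here $K_Q\ge0$ could concentrate, so we add a continuity argument. Configurations are now just maps $f$.

Suppose first that $\mathfrak d(\operatorname{disc}(P),\operatorname{cl}(P))\le c_1$, for a small constant $c_1$. Then $R\le c_1+\rho$, and (ii) shows that $K_Q$ is tame with absolute constants. Theorem B gives (19), and we conclude as before. We have proved, for every $P$ satisfying the hypotheses,
$$\mathfrak d(\operatorname{disc}(P),\operatorname{cl}(P))\le c_1\quad\Longrightarrow\quad\mathfrak d(\operatorname{disc}(P),\operatorname{cl}(P))\lesssim\rho\log(1/\rho).\tag{20}$$

For a configuration $f$, let $P_f$ be the flat cone metric, conformal to the round one, that has curvature $K(v)$ at $f(v)$. It is given, up to scale, by the formula of §4. Put $U(f)=\operatorname{disc}(P_f)$. The map $U$ is continuous. Indeed, $\Sigma(P_f)$ depends continuously on $f$, and Rivin's continuous bijection from configurations to labelled cusped spheres is a homeomorphism by invariance of domain.

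Let $Q_0$ be the chordal metric of the configuration $\mathrm{id}$. By (i) and (1), $\operatorname{cl}(Q_0)$ is within $O(\rho^2)$ of $\mathrm{id}$. Let $P'$ be the metric of curvature $K$ that is discretely conformal to $Q_0$, and put $f^0=\operatorname{cl}(P')$. Then $U(f^0)=\mathrm{id}$. Theorem B, applied to $Q_0$ and $P'$, gives $\mathfrak d(f^0,\mathrm{id})\lesssim r_*$.

Join $f^0$ to $f^1=\mathrm{id}$ by configurations $f^s$ that stay within $O(r_*)$ of $\mathrm{id}$. This is possible because collisions have codimension two. The metrics $P_{f^s}$ have $(\Omega,\delta/2)$-tame curvature and $O(r_*)$-dense vertices.

The continuous function $s\mapsto\mathfrak d(U(f^s),f^s)$ starts at $O(r_*)$. By (20), for small $\rho$ it cannot take the value $c_1$. So the hypothesis of (20) holds at $s=1$, that is, for $P$. ∎

## 8. Applications and sharpness

**Lemma 9.** Let $T$ be a geodesic triangle of small diameter at most $\varepsilon$, in a fixed closed Riemannian surface or in $\mathbb H^2$. Let $\bar T$ be the Euclidean triangle with the same sides. Then corresponding angles differ by $O(\operatorname{Area}\bar T)$, and there is a $(1+O(\varepsilon^2))$-bi-Lipschitz map $\bar T\to T$ that preserves arclength on the sides. The constants do not depend on the shape of $T$.

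*Proof.* Let $\alpha$ be the angle between sides $l_1,l_2$, and let $l_3$ be the third side. Let $\bar\alpha$ be the Euclidean angle and $s$ the semiperimeter. In constant curvature, with generalized sine $\operatorname{sn}$,
$$\tan^2\frac\alpha2=\frac{\operatorname{sn}(s-l_1)\operatorname{sn}(s-l_2)}{\operatorname{sn}(s)\operatorname{sn}(s-l_3)}.$$
The function $\log(\operatorname{sn}(x)/x)$ is smooth and even. Hence $\log\big(\tan\frac\alpha2/\tan\frac{\bar\alpha}2\big)$ extends to a smooth function of $(l_1,l_2,l_3)$ that vanishes when $l_1=0$ or $l_2=0$. It is therefore $O(l_1l_2)$. By the triangle comparison theorems, the same holds in variable bounded curvature. Thus $|\alpha-\bar\alpha|\lesssim l_1l_2\sin\bar\alpha$, which is the first claim.

Take normal coordinates at the vertex of $\alpha$. They distort lengths by a factor $1+O(\varepsilon^2)$. Let $\hat T$ be the straight triangle with the same vertices as $T$. In the frames given by the angle bisectors, the linear map $\bar T\to\hat T$ is diagonal, with entries $\cos\frac\alpha2/\cos\frac{\bar\alpha}2$ and $\sin\frac\alpha2/\sin\frac{\bar\alpha}2$. Both are $1+O(\varepsilon^2)$.

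Let $c$ be the third side of $T$, parametrized by arclength, and put $w=c\wedge c'$. The Christoffel symbols at $x$ are $O(|x|)$, and their quadratic form vanishes in the radial direction. Hence $|c''|\lesssim|w|$ and $|w'|\lesssim\varepsilon|w|$. So $w$ has constant sign and is constant up to a bounded factor.

The linearly parametrized chord $\hat c$ then satisfies $|c'-\hat c'|\lesssim\varepsilon|w|$ and $|c-\hat c|\lesssim\varepsilon^2|w|$. Map $\hat T$ to $T$ by $r\hat c\mapsto rc$, for $0\le r\le1$. The derivative sends the basis $(\hat c,\hat c')$ to $(c,c')$. By Cramer's rule it is $\mathrm{Id}+O(\varepsilon^2)$. ∎

**Proof of Corollary C.**

(1) By Lemma 9, the polyhedral surface is $(1+O(\varepsilon^2))$-bi-Lipschitz to $M$. Its curvature satisfies $|K|(B)\lesssim(s+\varepsilon)^2$ on balls $B$ of radius $s$. For hyperbolic triangles, apply the lemma twice and pass to the chordal metric using (i) and (ii) of §7. Now apply (1), and Theorem A with $\rho\asymp\varepsilon$.

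(2) The uniformizing map of $M$ is Hölder continuous with exponent $2\pi/\Theta$, so we may take $\rho\asymp\varepsilon^{2\pi/\Theta}$. The curvature at the finitely many cone points is tame. In the hyperbolic case, again use (i), (ii) and (1).

(3) Write the boundaries as radial graphs about an interior point of the body. The induced metrics on the sphere are uniformly bi-Lipschitz to the round metric, and they converge almost everywhere. Their normalized uniformizing maps and the inverses therefore converge uniformly [AB].

The total curvature is $4\pi$. The outer normals make an angle at most $\pi/2-c$ with the radial direction. So the normals over a small ball lie in a cap of area at most $2\pi-\delta$, and the curvatures are uniformly tame. Apply Theorem A. ∎

**Proof of Proposition D.** Tile $\mathbb C$ by $6\times4$ rectangles, one of them centred at $0$. Divide that rectangle into four triangles by joining its corners to $0$, and divide each of the others by a diagonal. This triangulation is Delaunay. It is strictly Delaunay at the eight edges of the four central triangles, because $3\arctan(3/2)<\pi$.

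Multiply the four edges at $0$ by $1+s$. For small $s>0$ this is a discrete conformal change, and it creates total absolute curvature $O(s)$.

To first order, two triangles of total area $12$ are stretched vertically by the factor $1+13s/4$. The other two, also of total area $12$, are stretched horizontally by $1+13s/9$. So the Beltrami coefficient $\mu$ of the new metric satisfies
$$\int\mu\,dA=78\Big(\frac19-\frac14\Big)s+O(s^2).$$
The principal solution of the Beltrami equation is $h(z)=z+b/z+\cdots$, where $\pi b=\int\mu\,dA+O(s^2)$. Fix a small $s$ with $b\ne0$. Then there are vertices $v,w$ with $h(v)-h(w)\ne v-w$.

Make the same modification once on the torus $\mathbb C/(6n\mathbb Z+4ni\mathbb Z)$. Its discrete uniformization is the original flat torus. Lift its classical uniformization to $h_n:\mathbb C\to\mathbb C$, normalized so that $\partial h_n$ has mean $1$. On a fundamental domain, Parseval's identity gives
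$$\|\partial h_n-1\|_2\le\|\bar\partial h_n\|_2\le\|\mu\|_2+\|\mu\|_\infty\|\partial h_n-1\|_2.$$
So these norms are bounded. By compactness of quasiconformal maps and uniqueness of the principal solution, $h_n\to h$ locally uniformly, up to additive constants. Also $\partial h_n$ is bounded away from the support of $\mu$, where it is holomorphic.

Rescale by $1/n$. The vertices are then $\rho$-dense with $\rho\asymp1/n$, and the curvatures are uniformly tame. The two period lattices differ by a linear map $\mathrm{Id}+O(n^{-2})$, while the two vectors from $v$ to $w$ differ by at least $c/n$. So the error is at least $c\rho$.

Finally, $\int\bar\partial h_n\,dA\to\pi b\ne0$. So for one fixed large $n$, the discrete and classical moduli of this torus differ. Its $m\times m$ covers have the same two moduli, the same triangles and the same vertex curvatures, while $\rho\to0$ as $m\to\infty$. ∎
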